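\documentclass[11pt]{amsart}
\usepackage[top=25mm, bottom=25mm, left=30mm, right=30mm]{geometry}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\tree}{\mathcal{T}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\wa}{\mathbf{a}}
\newcommand{\wb}{\mathbf{b}}
\newcommand{\ww}{\mathbf{w}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Dissipative limit sets of finitely generated Kleinian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Sullivan's recurrence theorem says that a finitely generated discrete group of isometries of $\Hy^3$ acts conservatively on its limit set. We show that it fails in $\Hy^n$ for every $n\ge4$. More precisely, we build a discrete free group of finite rank whose limit set has positive Lebesgue measure and is, up to a null set, the disjoint union of the translates of one Borel set. As a consequence, the limit set carries invariant measurable line fields, and the convex core contains embedded balls of every radius.
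\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a torsion-free discrete group of isometries of $\Hy^n$. It acts as a convergence group on the sphere $S^{n-1}$, preserving its limit set $\Lambda$ and the class of Lebesgue measure. A Borel set is \emph{wandering} if its translates by the elements of $F$ are pairwise disjoint. The action on $\Lambda$ is \emph{conservative}, or \emph{recurrent}, if every wandering subset of $\Lambda$ is null. At the other extreme, it is \emph{totally dissipative} if the translates of some wandering set cover almost all of $\Lambda$.

For $n=3$, Sullivan proved in \cite{Sullivan} that the action on $\Lambda$ is conservative whenever $F$ is finitely generated. This is the step through which finite generation enters his theorem that $\Lambda$ carries no invariant line field, and hence his rigidity theorem. His proof relies on the measurable Riemann mapping theorem. The result also follows from the tameness theorem \cite{Agol,CG} and the work of Canary \cite{Canary}. Neither argument is available for $n\ge4$.

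Other finiteness theorems are known to fail in higher dimensions, by the work of Kapovich and Potyagailo \cite{KP}, Kapovich \cite{Kcusp}, and Bowditch and Mess \cite{BM}. Much less is known about the ergodic theory at infinity, for which we refer to Kapovich's survey \cite[Section 10]{Ksurvey}. To our knowledge it has remained open whether the recurrence theorem extends. The two usual sources of finitely generated, geometrically infinite groups cannot decide this. Subgroups of geometrically finite groups of infinite covolume, such as the recent examples in \cite{CT}, have null limit sets. Infinite normal subgroups of lattices act conservatively \cite{Matsuzaki}.

We show that the recurrence theorem fails in every higher dimension, already for free groups.

\begin{theorem}\label{theo:main}
For every $n\ge4$ there is a finitely generated, free, discrete group $F$ of isometries of $\Hy^n$ whose limit set $\Lambda$ has positive Lebesgue measure, and whose action on $\Lambda$ is totally dissipative.
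\end{theorem}

The proof has a parallel in Azemar's work on random walks on convergence groups \cite{Azemar}. He compares the limit set with the Gromov boundary of an auxiliary hyperbolic space. The discrepancy consists of the \emph{finite boundary points}, which are limits of sequences that stay bounded in that space. They are exhausted by sets with many disjoint translates, and so no stationary measure sees them. Our situation is the opposite: if the finite boundary points carry Lebesgue measure, then a similar disjointness produces wandering sets of positive measure.

In place of the space of triples used in \cite{Azemar}, we work with a tree of tangent balls in $S^{n-1}$. It has distinguished paths, called threads, which play the role of the bounded sets. We arrange that some threads accumulate on sets of positive measure, and we show that the rest of the limit set is null.

The difficulty is to prescribe an infinite, aperiodic thread with finitely many generators. The stabilizer of each ball will be the fibre group of a cusped hyperbolic $3$-manifold. Position along a cusp of its infinite cyclic cover stores an integer. Passing from ball to ball can rescale this integer and branch according to its residue. These operations are enough to run a computer program, and the program steers the thread.

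Several ingredients are borrowed. Combining fibre groups in higher dimensions goes back to \cite{KP,Kcusp}. The rescaling is the spirality of Rubinstein and Wang \cite{RW}, which H.~Sun \cite{Sun} used in amalgams of fibred manifolds. Computing with affine maps of residue classes is due to Conway \cite{Conway}, and we use the reversible computation of Bennett \cite{Bennett} and Morita \cite{Morita}.

Theorem \ref{theo:main} has the following consequences. The last two are impossible for finitely generated groups in dimension three, by \cite{Sullivan} and \cite{Bowditch} respectively.

\begin{theorem}\label{theo:applications}
Let $F$ be as in Theorem \ref{theo:main}.
\begin{enumerate}
\item For every probability measure whose support generates $F$ as a semigroup, the hitting measure of the random walk is singular to Lebesgue measure.
\item There is an $F$-invariant measurable line field defined almost everywhere on $\Lambda$.
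\item The convex core of $\Hy^n/F$ contains embedded hyperbolic balls of every radius.
\end{enumerate}
\end{theorem}

Our groups contain parabolic elements and have nonempty domain of discontinuity. We do not claim that the line fields in (2) come from quasiconformal deformations.

\section{Preliminaries}

\subsection{Balls and parabolic maps}

Put $d=n-1\ge3$, and identify the isometries of $\Hy^n$ with the M\"obius maps of $\R^d\cup\{\infty\}$. We write $e=e_d$ for the last basis vector, and identify $\C$ with the span of $e_1,e_2$, so that $\C\subset e^\perp$.

Balls are round and open. The exterior $E(B)$ of a ball $B$ is the complement of its closure, and has a Poincar\'e metric $d_B$. A ball externally tangent to $B$ is a horoball of $E(B)$. If $B$ is a Euclidean ball, let $tB$ be the concentric ball with $t$ times the radius. For $t>1$, the exterior of $tB$ is the $d_B$-ball about $\infty$ of radius $\log\frac{t+1}{t-1}$. We set
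\[
B^\flat=\overline{\tfrac{41}{40}B},\qquad B^\sharp=\tfrac{21}{20}B,\qquad R_0=2\log81,\qquad R=3R_0,
\]
and record three facts.
\begin{itemize}
\item[(B1)] The complement of $B^\flat$ has $d_B$-diameter $R_0$. It meets every externally tangent ball whose radius is at least a quarter of that of $B$.
\item[(B2)] The $d_B$-distance from $E(B)\cap B^\flat$ to the complement of $B^\sharp$ exceeds $1/2$.
\item[(B3)] A point of $E(B)$ at $d_B$-distance more than $1/2$ from $\infty$ lies in $5B$.
\end{itemize}

Let $t_v$ be the translation by $v$ and let $I(x)=x/|x|^2$. Define $T_v=It_vI$ and $T^p_v=t_pT_vt_{-p}$. Suppose that a M\"obius map $\Phi$ sends $p\in\R^d$ to $p'\in\R^d$ with derivative $\lambda\rho$, where $\lambda>0$ and $\rho$ is orthogonal. Then
\begin{equation}\label{eq:conj}
\Phi\, T^p_v\,\Phi^{-1}=T^{p'}_{\rho v/\lambda}.
\end{equation}
Indeed, this is immediate for similarities, and $\Phi$ differs from a similarity by some $T^p_w$, which commutes with $T^p_v$.

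\subsection{The figure-eight knot group}

Let $G_0<\mathrm{PSL}_2(\C)$ be the figure-eight knot group. It is a torsion-free lattice with one cusp. There is a homomorphism $\chi:G_0\to\Z$ whose kernel is the fundamental group of a once-punctured torus, with the puncture corresponding to the cusp.

We conjugate $G_0$ so that $0$ and $\infty$ are parabolic fixed points, and the stabilizer of $\infty$ is $\{t_z\mid z\in\Z+\Z\tau\}$, with $\chi(t_1)=0$ and $\chi(t_\tau)=1$. Write $h(x+y\tau)=y$ for $x,y\in\R$. The stabilizer of $0$ is conjugate in $G_0$ to that of $\infty$. Hence it equals $\{T_{Jz}\mid z\in\Z+\Z\tau\}$ for some invertible $\R$-linear map $J:\C\to\C$ with
\begin{equation}\label{eq:chi}
\chi(t_z)=\chi(T_{Jz})=h(z).
\end{equation}
We let $G_0$ act on $\R^d\cup\{\infty\}$ by Poincar\'e extension. Since $d\ge3$, it preserves each of the half-spaces bounded by $e^\perp$.

Agol, Long and Reid proved in \cite{ALR} that every geometrically finite subgroup of a Bianchi group is \emph{separable}, that is, an intersection of subgroups of finite index. The same holds in $G_0$, which has finite index in a Bianchi group.

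\begin{lemma}\label{lemma:cover}
Let $H_0,H_1$ be horoballs centred at $\infty$ and $0$ in one of the half-spaces bounded by $e^\perp$. There is $\ell>0$ with the following property. Let $P_0,P_1$ have finite index in the stabilizers of $\infty,0$, and assume that their nontrivial elements $t_v$, $T_v$ have $|v|>\ell$. Then some finite index subgroup $G<G_0$ contains $P_0$ and $P_1$ and satisfies, for $i,j\in\{0,1\}$,
\begin{equation}\label{eq:near}
\gamma\in G,\quad \dist(H_i,\gamma H_j)\le R\quad\Longrightarrow\quad\gamma\in P_iP_j.
\end{equation}
\end{lemma}

\begin{proof}
Choose $r>1$ so that the $(R+1)$-neighbourhoods of $H_0$ and $H_1$ lie in $\{|x|>1/r\}$ and $\{|x|<r\}$ respectively. Put $\ell=2r$. Nontrivial elements of $P_0$ send $\{|x|<r\}$ into $\{|x|>r\}$, and nontrivial elements of $P_1$ send $\{|x|>1/r\}$ into $\{|x|<1/r\}$. By Klein combination, $A=\langle P_0,P_1\rangle$ is a geometrically finite free product.

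Let $\gamma\in A\setminus P_iP_j$. Removing an initial letter in $P_i$ and a final letter in $P_j$ does not change $\dist(H_i,\gamma H_j)$. So we may assume that $\gamma$ is an alternating word beginning in $P_{1-i}$ and ending in $P_{1-j}$. Then $\gamma H_j$ lies in $\{|x|<1/r\}$ if $i=0$, and in $\{|x|>r\}$ if $i=1$. Thus \eqref{eq:near} holds for $A$.

The elements $\gamma\in G_0$ with $\dist(H_i,\gamma H_j)\le R$ form finitely many double cosets $P_i\gamma P_j$, because $P_0$ and $P_1$ have finite index in cusp groups of a lattice. By separability, some finite index subgroup $G\supset A$ misses all of those that are not contained in $A$.
\end{proof}

In particular, $P_i$ is the full stabilizer of $H_i$ in $G$, and the centres of $H_0$ and $H_1$ lie in different $G$-orbits.

\subsection{Counter machines}

A \emph{counter machine} has finitely many states, finitely many counters with values in $\N=\{0,1,\dots\}$, and finitely many rules. A rule goes from one state to another, or to itself. It may require some counters to be zero and some to be positive, and it changes each counter by at most one. It only decreases counters that it requires to be positive.

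The machine is \emph{deterministic} if the rules leaving each state have disjoint domains. It is \emph{reversible} if, in addition, the rules entering each state have disjoint ranges. The next lemma is a form of Morita's theorem \cite{Morita}. We include the short argument.

\begin{lemma}\label{lemma:machine}
Let $f$ be a computable function from $\N$ to a finite set $A$. There is a reversible counter machine, with at least two counters, that has an initial state entered by no rule and distinct final states $q_a$, $a\in A$, left by no rule, and behaves as follows. Started at the initial state with counters $(i,0,\dots,0)$, it halts at $q_{f(i)}$.
\end{lemma}

\begin{proof}
A deterministic machine with these properties exists by Minsky's theorem \cite{Minsky}. Adding states, we may assume that at most two rules enter each state. Add two counters $y,z$. Whenever two rules enter a state $q$, redirect them to new states $a_0,a_1$. Add further states $b_k,c_k$, for $k=0,1$, and the rules
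\[
\begin{array}{ll}
a_k\to b_k \text{ if } z=0; & b_k\to b_k \text{ if } y>0,\text{ decreasing $y$ and increasing $z$};\\
b_k\to c_k \text{ if } y=0; & c_0\to c_1 \text{ if } z>0,\text{ decreasing $z$ and increasing $y$};\\
c_0\to q \text{ if } z=0; & c_1\to c_0,\text{ increasing $y$}.
\end{array}
\]
This routine takes $(a_k,y,0)$ to $(q,2y+k,0)$. The two ranges at $b_k$ are distinguished by whether $z=0$, and the two ranges at $c_k$ by whether $y=0$. So the new machine is reversible.
\end{proof}

\section{A free group with dissipative limit set}

We first describe a chain of balls that accumulates on a set of positive measure. We then encode it by congruences, and realize the congruences by a group.

\subsection{Chains of balls}

Let $D^\pm$ be the unit balls centred at $\pm e$. A \emph{move} is one of the similarities
\[
s_\lambda(x)=\lambda x+(2+2\lambda)e,\quad \lambda\in\{\tfrac14,1,4\},\qquad\qquad
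c_u(x)=\tfrac12\rho_ux+e+2u.
\]
Here $u\in\{\pm e_1,\dots,\pm e_{d-1}\}$, and $\rho_u$ sends $e$ to $u$, sends $u$ to $-e$, and fixes the vectors orthogonal to both. We call $c_u$ a \emph{turn}. For each move $m$, the ball $mD^-$ is externally tangent to $D^+$ at a point $p_m$. This point is $2e$ for $s_\lambda$, and $e+u$ for $c_u$.

Given a sequence of moves $(m_k)$ indexed by an interval of $\Z$, choose similarities $g_k$ with $g_{k+1}=g_km_k$. The \emph{chain} of the sequence is
\[
\dots,\ g_kD^-,\ g_kD^+,\ g_{k+1}D^-,\ g_{k+1}D^+,\ \dots
\]
It is well defined up to similarity. We call the ratio of $g_k$ the \emph{scale} at step $k$. Consecutive balls are tangent, and their radii differ by a factor of at most $4$. The centres lie on a polygonal path, which has a right-angled corner at the centre of $g_kD^+$ whenever $m_k$ is a turn. We say that the chain is \emph{separated} if $B_1^\sharp\cap B_2^\sharp=\emptyset$ for any two distinct, non-consecutive balls $B_1,B_2$.

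\begin{lemma}\label{lemma:oneturn}
If there is at most one corner strictly between the centres of two distinct, non-consecutive balls $B_1,B_2$ of a chain, then $B_1^\sharp\cap B_2^\sharp=\emptyset$.
\end{lemma}

\begin{proof}
Let $r_1,r_2$ be the radii. If there is no corner, the gap between the balls contains a diameter of a neighbour of each of them. Its length is then at least $\max(r_1,r_2)/2$. If there is one corner, the centre of $B_i$ is at distance at least $3r_i/2$ from it. The gap is then at least
\[
\tfrac32\sqrt{r_1^2+r_2^2}-r_1-r_2\ge\left(\tfrac{3}{2\sqrt2}-1\right)(r_1+r_2)>\tfrac1{20}(r_1+r_2).\qedhere
\]
\end{proof}

Write $s=s_1$, and consider the words $\wa=s\,s_{1/4}\,s$ and $\wb=s\,s_4\,s$. As maps, $\wa(x)=x/4+15e/2$ and $\wb(x)=4x+30e$. Hence
\begin{equation}\label{eq:wait}
\wa^Ns^5\wb^N=s^5\qquad\text{for all }N\ge0.
\end{equation}
So a chain can spend any number of steps on a fixed straight stretch, by shrinking and then growing again. This will give the program time to compute.

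\begin{proposition}\label{prop:chain}
There is a computable sequence of moves $(m_i)_{i\ge0}$ with the following property. For any positive integers $N_i$, the chain of the word
\begin{equation}\label{eq:word}
\ww=\wb^{N_0}\,(sm_0s)\ \wa^{N_1}s^5\wb^{N_1}\,(sm_1s)\ \wa^{N_2}s^5\wb^{N_2}\,(sm_2s)\cdots
\end{equation}
is separated, its radii tend to zero, and it accumulates on a set of positive measure.
\end{proposition}

\begin{proof}
We begin with the polygonal path. Let $Y\subset[0,1]$ be the Smith--Volterra--Cantor set, which has measure $1/2$ and whose gaps have dyadic endpoints. For each $k$, each interval of the $k$-th stage of $Y$, and each $y\in 2^{-k}\Z^{d-2}\cap[0,1]^{d-2}$, take the first gap in that interval which has not been taken before. This gives a computable sequence $(a_j,y_j)_{j\ge1}$ in which the $a_j$ are the midpoints of distinct gaps. It accumulates at every point of $Y\times[0,1]^{d-2}$.

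Write points of $\R^d$ as $(x_1,x_2,y)$, and start at $(a_1,0,y_1)$. Stage $j$ of the path changes one coordinate at a time, as follows. First move $x_2$ to $(-1)^jj$. Then move the first coordinate of $y$ to $2$, and then $x_1$ to $a_{j+1}$. Finally move the coordinates of $y$ to those of $y_{j+1}$, leaving the first for last and skipping those that already agree.

The path is injective, has dyadic vertices, and accumulates on $Y\times\R\times[0,1]^{d-2}$. The distance from stage $j$ to all stages after $j+1$ is at least half the length of the smaller of the gaps about $a_j$ and $a_{j+1}$. So, for the $k$-th segment, we can compute a number $\eta_k>0$ which bounds from below both its length and its distance to all non-adjacent segments.

To the corner between segments $k$ and $k+1$ assign a power of two $r_k\le\min(\eta_k,\eta_{k+1},1/k)/100$, in such a way that each $r_{k+1}/r_k$ is an odd power of two. We choose the $m_i$ so that the chain of $m_0s^7m_1s^7\cdots$ follows the path and has a ball of radius $r_k$ centred at the $k$-th corner. The move $m_0$ is the turn at the first corner.

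Consider a segment of length $\ell$ between corners of radii $r$ and $r'$. After the first of these turns the scale is $r/2$. For the next moves $m_i$ take $a$ copies of $s_{1/4}$, then $k$ copies of $s$, then $b$ copies of $s_4$, and then the required turn. Here $4^{-a}r/2=4^{-b}r'=:\epsilon$. The distance between the two corners is
\[
2r+\tfrac{61}{2}\cdot\tfrac43\left(\tfrac r2-\epsilon\right)+32k\epsilon+\tfrac{38}{3}(r'-\epsilon)+29r'
=\frac{67r+125r'-160\epsilon}{3}+32k\epsilon .
\]
The fraction on the right is smaller than $\ell$. It equals $(134\cdot4^a+125\cdot4^b-160)\epsilon/3$, which is a multiple of $32\epsilon$ when $a,b\ge3$. For small $\epsilon$ the dyadic number $\ell$ is also a multiple of $32\epsilon$, so we can solve for $k\in\N$. All these choices are computable.

By \eqref{eq:wait}, the chain of $\ww$ follows the same path, and its part before the first corner has length less than $20r_1$. Balls centred on segment $k$ have radius at most $\eta_k/100$, and their radii tend to zero as $k\to\infty$. This separates balls on non-adjacent segments. Lemma \ref{lemma:oneturn} deals with the other pairs.
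\end{proof}

\subsection{Encoding the chain by congruences}

\begin{definition}
A \emph{system} consists of a finite set $Q$ of states and finitely many instructions. An \emph{instruction} from $q$ to $q'$ is a bijection between residue classes,
\[
b+\alpha k\longmapsto b'+\alpha'k\qquad(k\in\Z),
\]
labelled by a move $m$. Here $\alpha,\alpha'$ are positive integers and $\alpha/\alpha'$ is the square of a rational number. The \emph{type} of the instruction is $(m,\alpha,\alpha')$. The instructions leaving a state must have disjoint domains and a common type. Those entering a state must have disjoint ranges and a common type.
\end{definition}

The instructions define a partial injection of $Q\times\Z$. A \emph{run} is a trajectory of this injection, extended as far as possible in both directions. Its labels determine a chain. The group will realize every run, including the unintended ones, so all of them have to be separated.

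\begin{proposition}\label{prop:system}
There are a system and a word $\ww$ as in Proposition \ref{prop:chain} such that every run either is labelled by $\ww$ or has at most one turn. Runs labelled by $\ww$ exist, and they start at a state entered by no instruction.
\end{proposition}

\begin{proof}
Put $m_{-1}=*$, where $*$ is not a move. Apply Lemma \ref{lemma:machine} to $f(i)=(m_{i-1},m_i)$, and denote the final states by $q_{\sigma,m}$. Let $N_i$ be the running time on input $i$.

Choose a different prime $p_j$ for each counter. Let a nonzero integer $x$ represent the counter values $\lfloor v_{p_j}(x)/2\rfloor$, where $v_p$ is the $p$-adic valuation. Thus counter $j$ is positive when $p_j^2$ divides $x$, and we use this test for $x=0$ too. Each rule becomes a bijection $x\mapsto ux$ between periodic subsets of $\Z$, where $u$ is a rational square. Disjointness of domains and of ranges holds on nonzero integers, and therefore at $0$ by periodicity.

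For each move $m$ take two copies of the machine. In the \emph{forward} copy, label every rule by $\wa$. In the \emph{backward} copy, invert every rule and label it by $\wb$. Join the copies by two kinds of rules.
\begin{enumerate}
\item For moves $m,m'$, the identity of $\Z$ goes from $q_{m,m'}$ in forward copy $m$ to $q_{m,m'}$ in backward copy $m'$. Its label is $s^5$.
\item A rule goes from the initial state of backward copy $m$ to that of forward copy $m$. It requires all counters except the first to be zero, and it increases the first. Its label is $sms$.
\end{enumerate}
Domains and ranges are still disjoint at every state.

Only rules of the second kind contain turns. Suppose that a trajectory uses such a rule, with label $sms$, to raise the first counter from $i$ to $i+1$. Followed forwards, it performs the computation on input $i+1$ and reaches $q_{m_i,m_{i+1}}$ in forward copy $m$. Followed backwards, it performs the computation on input $i$ and reaches $q_{m_{i-1},m_i}$ in backward copy $m$.

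If $m\neq m_i$, the trajectory stops at both of these states, so it has at most one turn. If $m=m_i$, it continues forwards to backward copy $m_{i+1}$, undoes the computation, and uses the rule labelled $sm_{i+1}s$. Likewise, if $i\ge1$, the previous rule of the second kind is labelled $sm_{i-1}s$. If $i=0$, the trajectory starts at $q_{*,m_0}$ in backward copy $m_0$, which no rule enters. So for $m=m_i$ the label of the trajectory is $\ww$.

It remains to split rules into instructions. Let $M$ be a common period of all domains and ranges. Take a rule $x\mapsto\alpha'x/\alpha$ from $A$ to $A'$. Its label has at least three letters, and begins and ends with $s$. Replace the rule by a path through new states, with one step for each letter. The first step consists of the identity maps of the classes modulo $M$ contained in $A$, and the last step of those contained in $A'$. The second step is $\alpha k\mapsto\alpha'k$. Any other step is the identity of $\Z$.

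This is a system, since all instructions at the old states have type $(s,M,M)$. Each run either refines a trajectory of the rules, or stays among the new states of a single rule. In the second case it has at most one turn.
\end{proof}

We fix this system, and call the runs labelled by $\ww$ \emph{principal}. We keep only the connected component of the graph of states that contains a given principal run. By Lemma \ref{lemma:oneturn} and Proposition \ref{prop:chain}, the chain of every run is separated.

\subsection{The group}

For a move $m$ with linear part $\lambda\rho$, and $z\in\C$, put
\[
U_z=T^{p_m}_{\rho Jz/(4\lambda)},\qquad \omega=\frac{4\lambda}{|p_m|^2}.
\]
We have $\omega=\lambda$ for $m=s_\lambda$, and $\omega=1$ for a turn. In both cases $\omega$ is a rational square.

\begin{lemma}\label{lemma:copies}
Let $(m,\alpha,\alpha')$ be a type, and let $\kappa$ be the rational number $\sqrt{\omega\alpha/\alpha'}$. There are M\"obius conjugates $(G_0^\pm,\chi^\pm)$ of $(G_0,\chi)$, preserving $D^\pm$, with the following properties.
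\begin{enumerate}
\item The stabilizers of $0$ and $p_m$ in $G_0^+$ consist of the maps $T_{\kappa z}$ and $U_{\omega z/\kappa}$ respectively, with $z\in\Z+\Z\tau$. On both maps $\chi^+$ takes the value $h(z)$.
\item The stabilizers of $0$ and $m^{-1}p_m=-2e$ in $G_0^-$ consist of the maps $T_z$ and $m^{-1}U_zm$ respectively, with $z\in\Z+\Z\tau$. On both maps $\chi^-$ takes the value $h(z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $p=p_m$, and conjugate $G_0$ by $\Phi(x)=I(\kappa x+I(p))$. This map takes $e^\perp\cup\{\infty\}$ to $\partial D^+$, and sends $\infty,0$ to $0,p$. It conjugates $t_z$ to $T_{\kappa z}$. Its derivative at $0$ is $\kappa|p|^2$ times the reflection in $p^\perp$. For both kinds of move, that reflection agrees with $\rho$ on $e^\perp$. So, by \eqref{eq:conj},
\[
\Phi\, T_{Jz}\,\Phi^{-1}=T^p_{\rho Jz/(\kappa|p|^2)}=U_{\omega z/\kappa}.
\]
Together with \eqref{eq:chi}, this gives (1). For (2), use the same formula for $\Phi$ with $\kappa=1$ and $p=-2e$. It conjugates $T_{Jz}$ to $T^{-2e}_{Jz/4}$, which equals $m^{-1}U_zm$ by \eqref{eq:conj}.
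\end{proof}

Let $L$ be a positive integer, and write $S_x=T_{Lx\tau}$ for $x\in\Z$. For each type put
\[
V=U_{L\alpha'\tau},\qquad P_0=\langle T_L,S_1\rangle,\qquad P^+=\langle U_L,V\rangle,\qquad P^-=m^{-1}P^+m.
\]
There are finitely many types, so we can take $L$ so large and so divisible that the following hold for all of them.
\begin{itemize}
\item[(L1)] The groups $P_0$ and $P^\pm$ lie in $G_0^\pm$. Lemma \ref{lemma:cover} applies to them, for the horoballs $H_0=D^\mp$ and $H_1=m^{\pm1}D^\mp$ of $E(D^\pm)$.
\item[(L2)] Each nontrivial element of $P_0$ or $P^+$ sends the complement of the ball of radius $1/160$ about its fixed point into that ball.
\end{itemize}
Let $G^\pm<G_0^\pm$ be the subgroup given by Lemma \ref{lemma:cover}, and let $K^\pm=G^\pm\cap\ker\chi^\pm$. This is the fundamental group of a finite cover of the punctured torus. The stabilizers of $H_0,H_1$ in $K^+$ are $\langle T_L\rangle$ and $\langle U_L\rangle$. In $K^-$ they are $\langle T_L\rangle$ and $\langle m^{-1}U_Lm\rangle$. The choice of $\kappa$ gives
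\begin{equation}\label{eq:levels}
\chi^+(V)=\chi^+(S_\alpha),\qquad \chi^-(m^{-1}Vm)=\chi^-(S_{\alpha'}).
\end{equation}
Hence $S_xH_1$ and $S_yH_1$ lie in the same $K^+$-orbit exactly when $x\equiv y\pmod\alpha$. The same holds for $K^-$ with $\alpha'$ in place of $\alpha$.

We now form a finite connected graph of groups. Each state $q$ gives two vertices $q^+$ and $q^-$. The group of $q^+$ is $K^+$ for the type of the instructions leaving $q$. The group of $q^-$ is $K^-$ for the type of those entering $q$. Where there are no such instructions we use the type $(s,1,1)$. Every edge has a \emph{transition map}, which conjugates the edge group at its second endpoint to the edge group at its first.
\begin{itemize}
\item A \emph{state edge} joins $q^-$ to $q^+$. Its group is $\langle T_L\rangle$ and its transition map is the identity.
\item An instruction $b+\alpha k\mapsto b'+\alpha'k$ from $q$ to $q'$ gives an \emph{instruction edge} from $q^+$ to $q'^-$. Its transition map is $S_b\,m\,S_{-b'}$. Its group is the stabilizer of $S_bmD^-$ at $q^+$, and the stabilizer of $S_{b'}m^{-1}D^+$ at $q'^-$.
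\end{itemize}

Let $F$ be the fundamental group of this graph of groups. By \eqref{eq:levels}, different edges at a vertex use different punctures. So $F$ is the fundamental group of a compact surface, glued from the vertex surfaces along boundary circles. If no instruction enters $q$, the puncture of $q^-$ given by $H_1$ is not used. The surface therefore has boundary, and \emph{$F$ is free of finite rank}.

Let $\tree$ be the Bass--Serre tree \cite{Serre}. We evaluate paths in the graph of groups, starting at a base vertex, by replacing each edge with its transition map. Loops give an action of $F$ by M\"obius maps. The paths representing a vertex $v$ of $\tree$ over $q^\pm$ give a coset $gK^\pm$, whose elements we call the \emph{charts} of $v$. Put $B_v=gD^\pm$. This assignment is $F$-equivariant.

In a chart of $v$, the neighbours of $v$ correspond bijectively, through their balls, to the horoballs in the orbits
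\begin{equation}\label{eq:neighbours}
K^\pm H_0\qquad\text{and}\qquad K^\pm S_xH_1.
\end{equation}
For $q^+$, the integer $x$ runs over the domains of the instructions leaving $q$. For $q^-$, it runs over the ranges of those entering $q$.

\subsection{Threads}

The two endpoints of a state edge of $\tree$ have common charts $g$ in which their balls are $gD^-$ and $gD^+$. These charts form a coset of $\langle T_L\rangle$. A \emph{site} on the edge is a map $\phi=gS_x$ with $x\in\Z$. Its \emph{configuration} is $(q,x)$, where $q$ is the state of the edge. The sites on one edge form a coset of $P_0$.

Suppose that an instruction labelled $m$ sends $(q,x)$ to $(q',x')$, where $x=b+\alpha k$ and $x'=b'+\alpha'k$. Then
\begin{equation}\label{eq:key}
S_x\,m\,S_{-x'}=\big(S_xV^{-k}S_{-b}\big)\big(S_b\,m\,S_{-b'}\big)\big(S_{b'}\,m^{-1}V^km\,S_{-x'}\big).
\end{equation}
By \eqref{eq:levels}, the first factor lies in the group of $q^+$ and the last lies in the group of $q'^-$. This identity is what lets one edge of the finite graph carry out infinitely many steps of the computation.

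By \eqref{eq:key}, if $\phi$ is a site with configuration $(q,x)$, then $\phi m$ is a site with configuration $(q',x')$ on another state edge. The balls $\phi D^-,\phi D^+,\phi mD^-,\phi mD^+$ belong to four consecutive vertices of $\tree$. We call $\phi m$ the \emph{successor} of $\phi$. Reading \eqref{eq:key} backwards, a site has a unique predecessor when its configuration is in the range of an instruction, and has none otherwise.

\begin{definition}
A \emph{thread} is a maximal sequence of successive sites, together with the path that it traces in $\tree$. It is \emph{principal} if its configurations form a principal run. The \emph{picture} of a thread is the coordinate system given by $\phi^{-1}$, for any of its sites $\phi$.
\end{definition}

State edges and instruction edges alternate along a thread, so its path does not backtrack. The picture is well defined up to similarity. In it, the balls of the thread form the chain of a run, which is separated. The group $F$ permutes the threads, of which there are countably many.

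\begin{lemma}\label{lemma:threads}
\leavevmode
\begin{enumerate}
\item Let $u,w$ be distinct neighbours of $v$. At most one thread contains $u,v,w$. If none does, then $d_{B_v}(B_u,B_w)>R$.
\item Let $\theta,\theta'$ be distinct threads containing adjacent vertices $u,v$. A set which misses $B_u^\sharp$ in the picture of $\theta'$ lies in $B_v^\flat$ in the picture of $\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), fix a chart $g$ of $v$. A thread through $u,v,w$ has a site $g\gamma$, with $\gamma\in G^\pm$, such that
\[
\{B_u,B_w\}=\{g\gamma H_0,\ g\gamma H_1\}.
\]
There is at most one such $\gamma$, since $P_0\cap P^\pm$ is trivial. Conversely, if $d_{B_v}(B_u,B_w)\le R$, then such a $\gamma\in G^\pm$ exists by \eqref{eq:near}. Both $\gamma H_0$ and $\gamma H_1$ appear in \eqref{eq:neighbours}. For $\gamma H_0$ this means that $\gamma\in K^\pm S_x$ for some $x$, so $g\gamma$ is a site. For $\gamma H_1$ it means that this site has a successor if the sign is $+$, and a predecessor if the sign is $-$. Its thread then contains $u,v,w$.

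For (2), take the sites $\phi,\phi'$ of $\theta,\theta'$ on the common edge if it is a state edge, and on the preceding state edges otherwise. Then $\phi^{-1}\phi'$ is a nontrivial element of $P_0$ in the first case, and of $P^+$ in the second. It carries the picture of $\theta'$ to that of $\theta$. In both pictures the two balls are $D^-,D^+$ in the first case, and $D^+,mD^-$ in the second. Their radii are at least $1/4$, so the ball of radius $1/160$ about their point of tangency lies in $B_u^\sharp\cap B_v^\flat$. Now apply (L2).
\end{proof}

The next proposition shows that whatever branches off a thread stays close to the ball at which it leaves.

\begin{proposition}\label{prop:packing}
Let $v_0,\dots,v_k$ be a path in $\tree$ without backtracking, with $k\ge1$. Write $B_i=B_{v_i}$.
\begin{enumerate}
\item The ball $B_k$ lies in $E(B_0)$, inside the closed $R_0$-neighbourhood of $B_1$.
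\item Suppose that $v_0,\dots,v_j$ is the longest initial part of the path on a thread $\theta$, and that $j\ge2$. In the picture of $\theta$, the ball $B_k$ lies in $B_j^\flat$. In particular it misses $B_0^\sharp$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use induction on $k$, the case $k=1$ being clear. We prove (2) first. Its last sentence follows from the rest, because the chain of $\theta$ is separated. We may assume that $j<k$.

Suppose that no thread contains $v_{j-1},v_j,v_{j+1}$. Apply (1) to $v_j,\dots,v_k$, and use Lemma \ref{lemma:threads}(1). We find that $B_k$ lies in $E(B_j)$, at distance more than $R-R_0>R_0$ from $B_{j-1}$. By (B1), it lies in $B_j^\flat$.

Suppose instead that a thread $\theta'$ contains $v_{j-1},v_j,v_{j+1}$. Then $\theta'\ne\theta$. By (2) for the shorter path $v_{j-1},\dots,v_k$, the ball $B_k$ misses $B_{j-1}^\sharp$ in the picture of $\theta'$. Lemma \ref{lemma:threads}(2) now gives (2).

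We turn to (1). If a thread contains $v_0,v_1,v_2$, it follows from (2) and (B1). Otherwise choose coordinates with $B_1=\{x_d<0\}$ and $B_0=\{x_d>1\}$. As before, $B_k$ lies in $E(B_1)$, at distance more than $R-R_0>\log2$ from $B_0$. So $B_k\subset\{0<x_d<1/2\}$. In $E(B_0)$, this set is within distance $\log 2<R_0$ of $B_1$.
\end{proof}

\begin{corollary}\label{cor:discrete}
The balls $B_v$ are pairwise disjoint, and the action of $F$ is faithful and discrete. Its limit set $\Lambda$ misses every $B_v$ and meets every $\partial B_v$.
\end{corollary}

\begin{proof}
Disjointness is part (1) of the proposition. So an element of $F$ which does not move $B_v$ off itself fixes $v$. The stabilizer of $v$ acts as a conjugate of $K^\pm$. It therefore acts faithfully and properly on $B_v$, and has limit points on $\partial B_v$.
\end{proof}

\subsection{Finite boundary points}

For an end $\xi$ of $\tree$, let $X_\xi$ be the set of limits of sequences $x_k\in B_{w_k}$ with $w_k\to\xi$. This is a compact set, and $fX_\xi=X_{f\xi}$ for $f\in F$.

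\begin{definition}
An end is \emph{finite} if some ray representing it lies on a single thread, and \emph{infinite} otherwise. The points of $X_\xi$, for finite $\xi$, are the \emph{finite boundary points}. The end of a principal thread is called \emph{principal}.
\end{definition}

The following is our counterpart of the disjointness lemma in \cite{Azemar}.

\begin{proposition}\label{prop:finite}
If $\xi$ is finite but not principal, then $X_\xi$ is a point. For principal $\xi$, the sets $X_\xi$ are pairwise disjoint subsets of $\Lambda$ of positive measure. The group $F$ acts freely on the set of principal ends.
\end{proposition}

\begin{proof}
Let $v_0,v_1,\dots$ be a ray on a thread $\theta$, with end $\xi$. Work in the picture of $\theta$, and write $B_j=B_{v_j}$. By Proposition \ref{prop:packing}(2), every point of $X_\xi$ is a limit of points of $B_j^\flat$ with $j\to\infty$.

Assume that $\theta$ is not principal. Then its chain is eventually straight. If the ray has finite Euclidean length, the sets $B_j^\flat$ converge to a point of $\R^d$. Otherwise they converge to $\infty$, because the radius of $B_j$ is at most $2/3$ of the distance from its centre to a fixed earlier centre on the straight part.

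Assume that $\theta$ is principal, and let $v_0$ be its first vertex. The radii tend to zero, so $X_\xi$ is the accumulation set of the chain. It has positive measure by Proposition \ref{prop:chain}, and lies in $\Lambda$ by Corollary \ref{cor:discrete}. Since the chain is separated, $X_\xi$ misses every open ball $B_j^\sharp$.

Let $\xi'\neq\xi$ be another end, and let $v_j$ be the last vertex of $\theta$ on the ray from $v_0$ to $\xi'$. Proposition \ref{prop:packing}(2), applied to paths beginning with $v_{j+2},v_{j+1},v_j$, gives $X_{\xi'}\subset B_j^\flat$. Hence $X_{\xi'}\cap X_\xi=\emptyset$.

Finally, suppose that $f\in F$ fixes $\xi$. Then $f\theta$ and $\theta$ share a ray, so they coincide by Lemma \ref{lemma:threads}(1). As $\theta$ has a first vertex, $f$ fixes all its vertices. The stabilizers of two adjacent edges are parabolic groups with different fixed points, so $f$ is trivial.
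\end{proof}

\subsection{Null sets in the limit set}

It remains to see that almost every limit point is a finite boundary point.

\begin{lemma}\label{lemma:cover-limit}
Every point of $\Lambda$ lies on some sphere $\partial B_v$ or in some set $X_\xi$.
\end{lemma}

\begin{proof}
A point $x\in\Lambda$ is a limit of points $x_k\in B_{w_k}$, since the union of the balls is invariant. After passing to a subsequence, there are three cases. If $w_k=v$ is constant, then $x\in\partial B_v$. If $w_k$ tends to an end $\xi$, then $x\in X_\xi$.

In the remaining case there is a vertex $v$ such that the paths from $v$ to $w_k$ pass through distinct neighbours $u_k$ of $v$. The horoballs $B_{u_k}$ of $E(B_v)$ are disjoint, so their spherical diameters tend to zero. So do the diameters of their $R_0$-neighbourhoods. By Proposition \ref{prop:packing}(1), we get $x\in\partial B_v$.
\end{proof}

\begin{proposition}\label{prop:null}
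The union of the sets $\Lambda\cap X_\xi$ over all infinite ends $\xi$ has measure zero.
\end{proposition}

\begin{proof}
Fix a vertex $v_0$, and let $v_0,v_1,\dots$ be the ray to an infinite end $\xi$. Write $B_j=B_{v_j}$. For infinitely many $j\ge2$, one of the following holds:
\begin{enumerate}
\item no thread contains $v_{j-1},v_j,v_{j+1}$;
\item some thread $\theta$ contains $v_{j-2},v_{j-1},v_j$ but not $v_{j+1}$.
\end{enumerate}
Take such a $j$, and a vertex $w$ whose path from $v_0$ passes through $v_{j+1}$. We claim that
\begin{equation}\label{eq:gap}
d_{B_j}(B_0,B_w)>1/2.
\end{equation}
In case (1), Lemma \ref{lemma:threads}(1) and Proposition \ref{prop:packing}(1) show that this distance is at least $R-2R_0$. In case (2), apply Proposition \ref{prop:packing}(2) to the path from $v_{j-2}$ to $w$, and to the path from $v_j$ to $v_0$. In the picture of $\theta$, the ball $B_w$ lies in $B_j^\flat$ while $B_0$ misses $B_j^\sharp$. So (B2) gives \eqref{eq:gap}.

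Now choose coordinates, independently of $\xi$, in which $\infty\in B_0$. By \eqref{eq:gap} and (B3), we have $X_\xi\subset\overline{5B_j}$ for infinitely many $j$. The balls $B_j$, $j\ge1$, are disjoint and lie in a bounded set, so their radii tend to zero. They also miss $\Lambda$. Hence no point of $X_\xi$ is a density point of $\Lambda$, and the Lebesgue density theorem finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
The group $F$ is free of finite rank, and it acts faithfully and discretely by Corollary \ref{cor:discrete}. Principal ends exist by Proposition \ref{prop:system}. Choose one from each $F$-orbit, and let $W$ be the union of the corresponding sets $X_\xi$. This is a countable union of compact sets. By Proposition \ref{prop:finite}, it is a wandering subset of $\Lambda$ of positive measure.

There are countably many spheres $\partial B_v$ and countably many finite ends. So Lemma \ref{lemma:cover-limit} and Propositions \ref{prop:finite} and \ref{prop:null} show that $\Lambda\setminus FW$ is null.
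\end{proof}

\section{Applications}

We now prove the three parts of Theorem \ref{theo:applications}. Throughout, $W\subset\Lambda$ is a wandering set of positive measure whose translates cover almost all of $\Lambda$.

\subsection{Random walks}

Let $\mu$ be a probability measure whose support generates $F$ as a semigroup. We make no assumption on its moments. By \cite[Theorem 1.1]{Azemar}, the random walk converges almost surely to a point of $\Lambda$. The hitting measure $\nu$ is $\mu$-stationary. The next argument is the maximum principle behind \cite[Lemma 4.5]{MT}, which is applied to finite boundary points in \cite{Azemar}.

\begin{corollary}
We have $\nu(FW)=0$. In particular, $\nu$ is singular to Lebesgue measure.
\end{corollary}

\begin{proof}
The function $u(f)=\nu(f^{-1}W)$ satisfies $u(f)=\sum_g\mu(g)u(fg)$. Its sum over $F$ is at most $1$, so it attains its maximum. It is therefore constant, and hence zero.
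\end{proof}

\subsection{Invariant line fields}

\begin{corollary}
For each $1\le k\le n-2$, there is an $F$-invariant measurable field of tangent $k$-planes defined almost everywhere on $\Lambda$.
\end{corollary}

\begin{proof}
Choose any Borel field on $W$, and carry it to $fW$ by the derivative of $f$. There is no ambiguity, because the translates are disjoint.
\end{proof}

\subsection{The convex core}

\begin{corollary}
The convex core of $\Hy^n/F$ contains embedded hyperbolic balls of every radius.
\end{corollary}

\begin{proof}
Let $u(x)$ be the visual probability measure of $W$ seen from $x\in\Hy^n$. The set $\{u>1/2\}$ is disjoint from its nontrivial translates, since $W$ is wandering. It lies in the convex hull of $\Lambda$, since from any point outside that hull $\Lambda$ is seen inside a hemisphere.

Approaching a density point of $W$, we find that $\sup u=1$. The formula for the Poisson kernel gives
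\[
1-u(y)\le e^{(n-1)\dist(x,y)}\,(1-u(x)).
\]
Hence $\{u>1/2\}$ contains balls of every radius.
\end{proof}

\end{document}
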